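\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\rm\bfseries{Remark}}[section]

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Cp#1{\mathbb{C}\mathrm{P}^{#1}}
\def\Rp#1{\mathbb{R}\mathrm{P}^{#1}}
\def\stmin{\smallsetminus}
\def\d{\partial}
\def\e{\varepsilon}
\def\D{\Delta}
\def\G{\Gamma}
\def\w{\omega}
\def\z{\zeta}

\begin{document}

\title[Knotting of symplectic hypersurfaces]
{Knotting of symplectic hypersurfaces in complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any $n\ge3$ and $d\ge8$ we construct infinitely many topologically
non-equivalent symplectic hypersurfaces of degree $d$ in $\Cp n$. Thus the
symplectic isotopy problem has a negative answer in every projective space of
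dimension at least three. We also show that every finitely presented group is
the fundamental group of a symplectic hypersurface in $\Cp3$, and that for
$d=8,12,16,\dots$ infinitely many smooth structures on the algebraic surface of
degree $d$ are realized by symplectic hypersurfaces of this degree.
\end{abstract}
\maketitle

\section{Introduction}

\begin{thm}\label{main}
For any $n\ge3$ and $d\ge8$, the space $\Cp n$ contains infinitely many
connected symplectic hypersurfaces of degree $d$ whose complements have
pairwise distinct homotopy types. If $n\ne4$, the hypersurfaces themselves have
distinct homotopy types as well. If $n=3$, every cyclic group is the
fundamental group of a symplectic hypersurface of degree $d$.
\end{thm}

Here a {\it symplectic hypersurface} is a closed symplectic submanifold of real
codimension two. The space $\Cp n$ carries the Fubini--Study form $\w$, whose
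class is the hyperplane class $h$, and a hypersurface has degree $d$ if it is
dual to $dh$.

Non-singular algebraic hypersurfaces of a given degree form a single isotopy
class. The symplectic isotopy problem asks whether every symplectic
hypersurface belongs to this class. In $\Cp2$, Gromov \cite{Gr} proved this for
$d\le2$, and work of Sikorav, Shevchishin, and Siebert and Tian reached $d\le17$,
see \cite{ST}. Finashin \cite{F} showed that the symplectic condition cannot be
replaced by the adjunction formula: an algebraic plane curve of degree $d\ge5$
can be knotted smoothly in infinitely many ways. His surfaces are not
symplectic. Homologous non-isotopic symplectic surfaces are known in other
$4$-manifolds \cite{FS,S1,PPV}, but we know of no earlier symplectic hypersurface
in a projective space which is not isotopic to an algebraic one.

In $\Cp3$ we can say more. The Lefschetz hyperplane theorem makes
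algebraic surfaces in $\Cp3$ simply connected, whereas in the symplectic
category there is no restriction on the fundamental group.

\begin{thm}\label{groups}
Let $G$ be a finitely presented group. For every sufficiently large $m$ there is
a connected symplectic hypersurface $Y\subset\Cp3$ of degree $4m$ with
$\pi_1(Y)\cong G$.
\end{thm}

The $d$-fold coverings of $\Cp2$ branched along the surfaces of \cite{F} embed
smoothly in $\Cp3$ with degree $d$, and have distinct Seiberg--Witten invariants.
The next theorem gives symplectic hypersurfaces with this property.

\begin{thm}\label{exotic}
For any $m\ge2$ there are infinitely many pairwise non-diffeomorphic symplectic
hypersurfaces of degree $4m$ in $\Cp3$, all homeomorphic to a non-singular
algebraic surface of degree $4m$.
\end{thm}

\begin{rem}
A symplectic hypersurface of degree $d\le3$ in $\Cp3$ is monotone, and so is
diffeomorphic to a del Pezzo surface \cite{OO}. Our method says nothing about
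degrees $4\le d\le7$. We also do not know if Theorems \ref{groups} and
\ref{exotic} hold in degrees not divisible by $4$.
\end{rem}

\subsection{The idea of the construction}
Two algebraic surfaces in $\Cp3$ always meet in a connected curve, but two nearby
symplectic quartics need not. The reason is an example of Auroux (see
\cite{Gi}): on the $4$-torus, a multiple of the symplectic class is dual to a
disconnected symplectic surface. A version of this example descends to the
Kummer quartic. If $m$ copies of a quartic meet along a curve with $k$
components, then the smoothing of their union has the fundamental group of the
complete bipartite graph on $k+m$ vertices.

This hypersurface can then be twisted over an annulus which joins two components
of the curve. The operation is a relative of the annulus surgeries discussed in
\cite{F}, and is an ambient form of the Luttinger surgery, which is related to
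braiding along annuli in \cite{ADK}. It adds relations to the fundamental
group. For other realizations of arbitrary groups, by symplectic surgery and by
dual complexes, see \cite{Go,KK}.

Finally, one component of the curve can be reversed at the price of changing the
symplectic form, in the spirit of \cite{MT,S2}. The hypersurface thus has a
second symplectic structure. For that structure our twists are not Luttinger
surgeries, and this is why they change the Seiberg--Witten invariants.

\subsection{Disconnected curves on a quartic}
Let $C=C_1\sqcup\dots\sqcup C_k$ be a symplectic surface with $k$ components in
a symplectic $4$-manifold $Z$. A {\it box} for $C$ is an embedded product
$B=S^1\times I\times\D\subset Z$ with the following properties. The interval $I$
has $0$ in its interior, $\D\subset\R^2$ is a disc, and in the coordinates
$(\theta,r,x,y)$ the symplectic form is a positive constant times
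$d\theta\wedge dr+dx\wedge dy$. For each $a$ we have
$C_a\cap B=S^1\times\ell_a$, where $\ell_a$ is a straight segment joining
interior points of the two bases of $I\times\D$, and $C_a\stmin B$ is connected.

\begin{prop}\label{quartic}
Let $e\ge4$ and $k\in\{2,3\}$. There are a non-singular quartic $Z\subset\Cp3$
and a symplectic surface $C\subset Z$, dual to $eh$, which has $k$ components
and admits a box $B$. If $e>4$, there is also a non-singular algebraic surface
$S$ of degree $e-4$, transverse to $Z$, such that the curve $H=S\cap Z$ misses
$B$ and meets $C$ transversally and positively.
\end{prop}

This is proved in the Appendix. Note that $C_a\cdot C_a=eh\cdot C_a>0$.

\subsection{A twisted covering}\label{covering}
Fix $m\ge2$ and a tubular neighborhood $\nu=\nu_1\sqcup\dots\sqcup\nu_k$ of $C$.
We take $\nu\cap B$ to be the part of $\nu$ over $C\cap B$, with fibers round
discs of a fixed radius in the $(x,y)$-planes. Let $u$ be the fiber coordinate
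on $\nu$, that is, the tautological section of the pulled back normal bundle.
Gluing this bundle to the trivial one outside $\nu$ by means of $u$, we get a line
bundle $L\to Z$ with $c_1(L)=eh$, and a section $\sigma$ which equals $u$ on
$\nu$ and has no zeros elsewhere.

Choose a small section $g$ of $L^m|_C$, equal to a non-zero constant on
$C\cap B$, whose zeros are non-degenerate and positive. It has zeros on every
$C_a$. Pull it back to $\nu$ and put
$$
s=\sigma^m-\chi g,\qquad D=\{s=0\}\subset Z,\qquad Y=\{t^m=s\}\subset L,
$$
where $\chi=\chi(|u|)$ equals $1$ near $C$ and $0$ near $\d\nu$. Thus
$D=\{u^m=g\}$, and $Y\to Z$ is a cyclic covering branched along $D$. Over
$Z\stmin\nu$ it consists of $m$ {\it sheets} $t=\z\sigma$, indexed by the $m$-th
roots of unity $\z$.

Straighten the tubes around the $\ell_a$ by a diffeomorphism of $I\times\D$
preserving $r$. Then $L$, $\sigma$ and $s$ over $B$ are pulled back from the
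level disc $\D=\{r=0\}$. The part of $Y$ over $B$ becomes
$$
\widetilde B=S^1\times I\times F,
$$
where $F\to\D$ is a cyclic covering with $m$ branch points in each disc
$\nu_a\cap\D$.

By a {\it bridge} between $\nu_a$ and $\nu_b$, $a\ne b$, we mean an embedded arc
$\eta$ inside $\D$ which joins a branch point in $\nu_a$ to one in $\nu_b$,
contains no other branch points, and meets $\nu$ only in two end intervals. It has
one lift $\eta_\z\subset F$ through each sheet. Two distinct lifts form a circle
$\eta_\z\cup\eta_{\z'}$, called a {\it circle over $\eta$}.

Take a family of disjoint bridges, and let $\beta$ be any product of positive
and negative Dehn twists of $F$ along circles over them. We denote by $Y_\beta$
the result of cutting $\widetilde B\subset Y$ along $S^1\times0\times F$ and
regluing by $\mathrm{id}\times\beta$.

\begin{prop}\label{embedding}
If $e=4$, then $Y_\beta$ is diffeomorphic to a symplectic hypersurface of degree
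$4m$ in $\Cp3$. If $e>4$ and $m=2$, then, for a suitable choice of $C$, $\nu$ and
$g$, there is a connected symplectic hypersurface of degree $e+4$ in $\Cp3$
with fundamental group $\pi_1(Y_\beta)$.
\end{prop}

Let $\G$ be the complete bipartite graph whose vertices are the numbers
$1,\dots,k$ on one side and the sheets on the other. With a circle
$v=\eta_\z\cup\eta_{\z'}$ over a bridge between $\nu_a$ and $\nu_b$ we associate
the $4$-cycle $[v]=(a,\z,b,\z')$ in $\G$.

\begin{prop}\label{pi1}
For each bridge $\eta$ of a disjoint family choose distinct sheets
$\z_0,\dots,\z_l$, $l\ge1$, and an integer $j$, all depending on $\eta$. Put
$$
v_i=\eta_{\z_{i-1}}\cup\eta_{\z_i},\qquad
\beta_\eta=\tau_{v_1}\cdots\tau_{v_{l-1}}\tau_{v_l}^{\,j},\qquad
\beta=\prod_\eta\beta_\eta,
$$
where $\tau_v$ is the Dehn twist along $v$. Then $\pi_1(Y_\beta)$ is the quotient
of $\pi_1(\G)$ by the relations $[v_1]=\dots=[v_{l-1}]=[v_l]^j=1$, imposed for
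every $\eta$.
\end{prop}

For a closed oriented $4$-manifold $X$ with $b_2^+>1$, let $\|SW_X\|$ be the sum
of the absolute values of its Seiberg--Witten invariants over all Spin$^c$
structures.

\begin{prop}\label{sw}
Let $e=4$ and $k=2$, and take $C$ from the Appendix. There are $m$ disjoint
bridges with the following property. Choose a circle $v_i$ over the $i$-th
bridge, $i=1,\dots,m$. Then there are signs $\epsilon_i=\pm1$ such that for all
integers $j_i$
$$
\|SW_{Y_\beta}\|\ge\prod_{i=1}^m|1+\epsilon_ij_i|,\qquad\text{where }
\beta=\prod_{i=1}^m\tau_{v_i}^{\,j_i}.
$$
\end{prop}

\subsection{Proofs of the theorems in $\Cp3$}\

\smallskip
\noindent{\bf Proof of the last claim of Theorem \ref{main}.}
Take $e=d-4$ and $k=m=2$, so that $\G$ is a circle. Take one bridge, the circle
$v$ over it, and $\beta=\tau_v^j$ with $j\ge0$. Propositions \ref{embedding} and
\ref{pi1} give a symplectic hypersurface of degree $d$ with fundamental group
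$\Z/j\Z$. \qed

\smallskip
The other claims of Theorem \ref{main} are deduced from this one in Section
\ref{higher}.

\smallskip
\noindent{\bf Proof of Theorem \ref{groups}.}
Choose a finite connected simplicial $2$-complex with fundamental group $G$
which is a union of triangles. After barycentric subdivision its vertices have
colors $1,2,3$, and each triangle has a vertex of every color. If two distinct
vertices $w,w'$ of the same color have a common neighbor $u$, identify an edge
$uw$ with an edge $uw'$. This does not change $\pi_1$ and reduces the number of
vertices. We allow multiple edges and never identify triangles. When no such
move is possible, each vertex has exactly one neighbor of each of the other two
colors. By connectedness only three vertices remain.

So $G$ is the fundamental group of a complex obtained from $m$ triangles with
common vertices $1,2,3$ by identifying some sides having the same ends. Adding
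copies of a triangle, attached along the same three edges, we can make $m$ any
larger number.

Before the sides are identified, the union of the triangles retracts by
deformation onto the graph $\G$ with $k=3$, the sheets being the centers of the
triangles. Identifying the sides $ab$ of the triangles $\z$ and $\z'$ kills the
cycle $(a,\z,b,\z')$. For every class of at least two identified sides $ab$,
take a bridge between $\nu_a$ and $\nu_b$. Let $\z_0,\dots,\z_l$ list the
triangles of this class, and put $j=1$. For each pair $a,b$ there are at most
$m/2$ such classes. Hence at most $m$ bridges end in each $\nu_a$, and they can
be chosen disjoint. Now apply Propositions \ref{embedding} and \ref{pi1} with
$e=4$. \qed

\smallskip
\noindent{\bf Proof of Theorem \ref{exotic}.}
In Proposition \ref{sw}, let $v_1,\dots,v_{m-1}$ correspond to the $m-1$ pairs of
sheets which contain a fixed sheet. Put $j_i=\epsilon_i$ for $i<m$, and let
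$j_m$ vary. The cycles $[v_1],\dots,[v_{m-1}]$ generate $\pi_1(\G)$. So all the
$Y_\beta$ are simply connected symplectic hypersurfaces of degree $d=4m$.

Their total Chern class is $(1+h)^4/(1+dh)$. Therefore they are spin, and have the
Euler characteristic and the signature of the algebraic surface of degree $d$.
Their intersection forms are thus isomorphic to its indefinite even form, and
they are homeomorphic to it by \cite{Fr}. The numbers
$\|SW_{Y_\beta}\|\ge2^{m-1}|1+\epsilon_mj_m|$ are unbounded, so infinitely many
diffeomorphism types occur. \qed

\section{The fundamental group after the twisting}\label{sec-pi1}

Let $Y^\circ$ be the complement in $Y$ of the interior of $\widetilde B$. Define
$\varphi\colon Y\to\G$ by sending the preimage of $\nu_a$ to the vertex $a$, a
collar of $\d\nu_a$ in the sheet $\z$ to the edge $a\z$, and the rest of this
sheet to the vertex $\z$. We may assume that on $\widetilde B$ the map $\varphi$
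factors through the projection to $F$. Note that $\varphi(v)=[v]$.

\begin{lem}\label{graph}
The map $\varphi_*\colon\pi_1(Y^\circ)\to\pi_1(\G)$ is an isomorphism.
\end{lem}

\begin{proof}
The manifold $Y^\circ$ is a union of $m$ copies $W_\z$ of the connected manifold
$W=\mathrm{Cl}(Z\stmin(B\cup\nu))$ and of the preimages $V_a$ of
$\mathrm{Cl}(\nu_a\stmin B)$. Each $W_\z\cap V_a$ is a circle bundle over the
connected surface $C_a^\circ=\mathrm{Cl}(C_a\stmin B)$. By the Van Kampen theorem
it suffices to show that the $V_a$ are connected, and that the groups
$\pi_1(W_\z)$ and $\pi_1(V_a)$ map trivially to $\pi_1(Y^\circ)$.

Away from the zeros of $g$, the projection $V_a\to C_a^\circ$ is a fibration. Its
fiber is the Milnor fiber of $t^m-u^m$, which is connected. The preimage of a
small disc around a zero of $g$ retracts by deformation onto the cone
$t^m=u^m$, and so is contractible. Since $g$ has a zero in $C_a^\circ$, all loops
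in a fiber are contractible in $V_a$. This applies to the meridian of $C_a$
lying in $W_\z$.

The manifold $Z\stmin B$ is simply connected, since $B$ is a regular neighborhood
of a circle. Hence $\pi_1(W)$ is normally generated by the meridians of the
$C_a$, and $\pi_1(W_\z)$ maps trivially. Finally, any loop in $V_a$ can be pushed
off the singular fibers. It is then homotopic to a product of a loop in a fiber
and a loop in $W_\z\cap V_a$. Thus $\pi_1(V_a)$ maps trivially too.
\end{proof}

\noindent{\bf Proof of Proposition \ref{pi1}.}
After the regluing, $I\times F$ is still a handlebody. Its fundamental group is
obtained from that of its boundary by equating each path $\gamma$ in the bottom
copy of $F$, with ends on $\d F$, to the path $\beta\gamma$ in the top copy. By Lemma
\ref{graph}, $\pi_1(Y_\beta)$ is therefore the quotient of $\pi_1(\G)$ by the
relations
\begin{equation}\label{rel}
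\varphi(\beta\gamma)=\varphi(\gamma)\quad\text{for all paths $\gamma$ in $F$ with
ends on $\d F$.}
\end{equation}
The map $\tau_v^j$ inserts $v^{\pm j}$ into a path at each of its crossings with
$v$. So the relations listed in the Proposition imply \eqref{rel}.

Conversely, fix a bridge $\eta$. As the bridges are disjoint arcs, there is a path
in $\D$ with ends on $\d\D$ which avoids the branch points and the other bridges
and crosses $\eta$ once. Let $\gamma_i$ be its lift which crosses
$\eta_{\z_{i-1}}$. It crosses $v_i$ once and $v_{i-1}$ once (if $i>1$), and misses
all the other circles used in $\beta$. Suppose that
$[v_1]=\dots=[v_{i-1}]=1$ has been deduced from \eqref{rel}. Then the twists along
these circles do not affect the images of paths under $\varphi$. So \eqref{rel}
for $\gamma_i$ gives $[v_i]=1$ if $i<l$, and $[v_l]^j=1$ if $i=l$. Induction on $i$
finishes the proof. \qed

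\section{The symplectic embeddings}

For a complex-valued covector $\xi$ on a symplectic vector space, let $\{\xi\}$
be the Poisson pairing of its real and imaginary parts. We normalize it by
$\{dx+i\,dy\}=1$ for the form $dx\wedge dy$. This is a real quadratic form, and
$\{\lambda\xi\}=|\lambda|^2\{\xi\}$ for $\lambda\in\C$. The inequality
$\{\xi\}>0$ means exactly that $\xi$ is onto, that its kernel is symplectic, and
that $\xi$ gives this kernel its symplectic co-orientation.

Let $Z$ be a symplectic hypersurface in any symplectic manifold, and
$\pi\colon N\to Z$ its normal bundle. Given a Hermitian metric and a connection on
$N$, with angular form $\alpha$, a neighborhood of $Z$ is symplectomorphic to a disc
bundle with the form $\pi^*\w+\frac12d(|t|^2\alpha)$. We call such a tubular
neighborhood {\it standard}. In it the horizontal and the vertical spaces are
symplectically orthogonal. So, if $\Phi$ is a fiberwise polynomial with values in
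a line bundle over $Z$, then along its zero set
\begin{equation}\label{bracket}
\{d\Phi\}=|\d_t\Phi|^2+\{\nabla\Phi\}.
\end{equation}
Here $\nabla$ is the horizontal derivative, and the last term is computed with a
form on $TZ$ which differs from $\w$ by $O(|t|^2)$. A point where
$\Phi=\d_t\Phi=0$ is called a {\it ramification point}. At such a point
$\nabla\Phi$ does not depend on the connection.

\begin{lem}\label{small}
Let $\Phi=t^m+a_1t^{m-1}+\dots+a_m$, where $a_i$ are smooth sections of $N^i$.
Assume that $\{\nabla\Phi\}>0$, with respect to $\w$, at every ramification
point. Take a tubular neighborhood of $Z$ which is standard over a neighborhood
of the projections of these points. Then for small $\e>0$ the function
$\Phi_\e(t)=\Phi(t/\e)$ satisfies $\{d\Phi_\e\}>0$ along its zero set. This zero
set is a symplectic hypersurface homologous to $mZ$.
\end{lem}

\begin{proof}
The zero set of $\Phi_\e$ is the compact set $\{\Phi=0\}$ rescaled by $\e$. On a
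fixed neighborhood of the ramification points in the latter set, the last term of
\eqref{bracket} is positive for all small $\e$. The rest consists of local graphs
over $Z$, which converge to $Z$ in the $C^1$ topology, with the right
co-orientation. The homology class is found by intersecting with a fiber.
\end{proof}

Apply the Lemma to $C\subset Z$ and the polynomial $u^m-g$, choosing $\nu$
standard near the zeros of $g$. It shows that, for small $g$, the surface $D$ of
\S\ref{covering} is symplectic and $\{\nabla s\}>0$ along $D$.

\begin{lem}\label{twist}
The manifold $Y_\beta$ is diffeomorphic to the zero set in $L$ of a fiberwise
monic polynomial $\Phi$ of degree $m$, equal to $t^m-s$ outside $B$, with
$\{\nabla\Phi\}>0$ at all its ramification points.
\end{lem}

\begin{proof}
Twists over different bridges commute, so we treat one bridge $\eta$ at a time.
Let $U\subset\D$ be a thin disc around $\eta$. The section $s$ has two zeros in
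$U$, both positive. For any $R>1$ there is therefore an orientation preserving
diffeomorphism $z\colon U\to\{|z|\le3R\}$ such that $s=z^2-1$ near these zeros. The
function $s/(z^2-1)$ is smooth and has no zeros on $U$. Changing the
trivialization of $L$ by its $m$-th root, we bring the equation of $Y$ over
$S^1\times I\times U$ to the form
$$
Q(t)-z^2=0,\qquad Q(t)=t^m+1.
$$
Up to isotopy, $\eta$ is the segment $[-1,1]$. Its lifts are the preimages, under
the projection to the $t$-line, of the radii joining $0$ to the roots of $Q$. Hence a
circle over $\eta$ is isotopic to the preimage of a chord joining two roots. By
the Picard--Lefschetz theorem, the half-twist of the roots along this chord has
as monodromy the Dehn twist along that circle. So the part of $\beta$ supported
over $U$ is the monodromy of a loop $Q_r$, $r\in I$, of monic polynomials of
degree $m$ with simple roots, such that $Q_r=Q$ near $\d I$. Put
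$$
\Phi=Q(t)+\psi(z)\bigl(Q_r(t)-Q(t)\bigr)-z^2,
$$
where $0\le\psi\le1$, $\psi=1$ for $|z|\le R$, and $\psi=0$ for $|z|\ge2R$.

For large $R$, the critical values of all polynomials $Q+c(Q_r-Q)$,
$0\le c\le1$, are smaller than $R^2$ in absolute value. So there is no
ramification over $|z|\ge R$, and the modified family of surfaces has the required
monodromy. At a ramification point with $|z|<R$ we have $z\ne0$, because $Q_r$ has
simple roots. The derivative of $\Phi$ along the level disc is $-2z\,dz$, so it
preserves orientation. Now $\{\nabla\Phi\}$ is a positive multiple of the sum of
the Jacobians of $\Phi$ in $(\theta,r)$ and in $(x,y)$. The first vanishes, as
$\Phi$ does not depend on $\theta$, and the second is positive. At the ramification
points outside the modified region, $\nabla\Phi=-\nabla s$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{embedding}.}
If $e=4$, then $L$ is the normal bundle $N$ of $Z\subset\Cp3$, and the claim
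follows from Lemmas \ref{small} and \ref{twist}.

Let $e>4$ and $m=2$. We will smooth the divisor $2Z+S$. By a symplectic isotopy
near $C\cap H$ we make $C$ and $H$ the coordinate axes of a Darboux chart $\C^2$ at
each intersection point \cite[Lemma 2.3]{Go}. Choose a section $p$ of
$L\otimes N^{-1}$ which vanishes exactly on $H$, with $\{\nabla p\}>0$ there. We
may assume that $H\cap\nu$ is a union of fibers of $\nu$, that $(p,\sigma)$ are
the complex Darboux coordinates near these fibers, and that $g$ is a non-zero
constant times $p$ there. Since $2C_a\cdot C_a-H\cdot C_a=(e+4)h\cdot C_a>0$, this
is compatible with the positivity of the zeros of $g$, and $g$ has a zero on each
$C_a\stmin H$. We can now write $s=\sigma^2+4p\rho$, where the section $\rho$ is
smooth and is a non-zero constant near each point of $C\cap H$.

Take a standard neighborhood of $Z$, with fiber coordinate $q$, whose metric and
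connection are trivial near $C\cap H$. The tangent spaces of $S$ along $H$ can be
turned into $TH\oplus N$ through complex hyperplanes transverse to $Z$. So, after a
symplectic isotopy of $S$ which keeps $S\cap Z=H$, we may assume that
$S\cap\{|q|\le3\delta\}$ is the union of the fibers over $H$, for some small
$\delta>0$.

Substitute $t=2pq-\sigma$ in the polynomial $\Phi$ of Lemma \ref{twist} and divide
by $4p$. The result is a fiberwise polynomial $\Psi$ on $N$, equal to
$pq^2-\sigma q-\rho$ outside $B$. Put $\Psi_\e(q)=\e^2\Psi(q/\e)$. Outside $B$,
$$
\Psi_\e=pq^2-\e\sigma q-\e^2\rho .
$$
Cut off the last two terms in the region $\delta\le|q|\le2\delta$. The zero set
then continues as $S$, and we obtain a closed set $X\subset\Cp3$. We claim that
$\{d\Psi_\e\}>0$ along the zero set for small $\e$. Then $X$ is a symplectic
hypersurface, of degree $8+(e-4)$.

Otherwise there is a sequence of points where the inequality fails, with
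$\e\to0$. We may assume that it converges, and we let $x$ be the projection of
the limit to $Z$. If $x\notin H$, the leading coefficient of $\Psi$ is non-zero
near $x$. Our substitution preserves the sign of $\{\nabla\Phi\}$ at the ramification
points, so the proof of Lemma \ref{small} gives a contradiction. If $x\in H$ and the
limit of $q$ is non-zero, the equation converges to $pq^2=0$, for which the
inequality holds. It remains to consider $x\in H$ and $q\to0$. On the zero set
$(2pq-\e\sigma)^2=\e^2s$, so \eqref{bracket} reads
$$
\{d\Psi_\e\}=\e^2|s|+\{q^2\nabla p-\xi\},\qquad
\xi=\e q\nabla\sigma+\e^2\nabla\rho .
$$
If $x\notin C$, then $s(x)=\sigma(x)^2\ne0$. As $\{\nabla p\}>0$ at $x$, the
second term is at least $-\mathrm{const}\cdot|\xi|^2$, and $|\xi|^2=o(\e^2)$. So the
sum is positive. If $x\in C$, then $\rho$ is a non-zero constant near $x$. Hence
$q\ne0$ on the zero set, and the second term is
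$|q|^2\{q\,dp-\e\,d\sigma\}>0$. The claim is proved.

We now find $\pi_1(X)$. Our substitution identifies $\{\Psi=0\}$ with
$Y_\beta\stmin H'$, where $H'=\{p=0,\ t=\sigma\}$ is a copy of $H$. Near $H'$, in
the coordinate $w=1/q$, the manifold $Y_\beta$ is given by $p=w(\sigma+\rho w)$, and
$H'$ by $w=0$. Thus $X$ is the union of the complements of tubular neighborhoods
of $H'\subset Y_\beta$ and of $H\subset S$, glued along their connected
boundaries so that the meridians match.

The last equation, near a point of $C_a\cap H$, shows that a meridian of $H'$ is
the core of an annular fiber of the map $V_a\to C_a^\circ$ from Section
\ref{sec-pi1}. Moving it towards a zero of $g$ outside $H$, we contract it in
$Y_\beta\stmin H'$. Hence $\pi_1(Y_\beta\stmin H')=\pi_1(Y_\beta)$. Next,
$H'\subset Y^\circ$ meets only one sheet, so $\varphi(H')$ lies in a tree. By Lemma
\ref{graph}, $\pi_1(H')$ maps trivially to $\pi_1(Y_\beta)$. Finally, $S$ is simply
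connected, so $\pi_1(S\stmin H)$ is normally generated by a meridian. The Van
Kampen theorem gives $\pi_1(X)=\pi_1(Y_\beta)$. \qed

\section{A second symplectic form on the covering}

Let $T_1,\dots,T_m$ be disjoint Lagrangian tori in a closed symplectic
$4$-manifold $X$, and let $X^\circ$ be the complement of their tubular
neighborhoods. Let $\mu_i$ be a meridian of $T_i$, and $\lambda_i'$ the Lagrangian
push-off of an essential simple curve on $T_i$.

\begin{lem}\label{surgery}
Assume that $b_2^+(X^\circ)>1$. If $X'$ is obtained by the torus surgeries which
kill the primitive classes $p_i\mu_i+q_i\lambda_i'$, then
$\|SW_{X'}\|\ge\prod|p_i|$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the sum of the Seiberg--Witten invariants of $X'$ over those
Spin$^c$ structures which restrict to the canonical one on $X^\circ$. By the
product formula of Morgan, Mrowka and Szab\'o \cite{MMS}, if all the pairs
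$(p_i,q_i)$ but one are fixed, then $|\Sigma|$ is the absolute value of a linear
function of the remaining pair.

Suppose that all $p_i=1$. These are Luttinger surgeries. So $X'$ has a symplectic
form which is unchanged on $X^\circ$ and for which the core tori are Lagrangian
\cite{ADK}. The structures entering $\Sigma$ differ from the canonical one by
classes dual to combinations of the core tori, and these have zero area. By Taubes
\cite{T1,T2}, the canonical structure has invariant $\pm1$, and every other
structure with non-zero invariant differs from it by a class of positive area.
Hence $|\Sigma|=1$.

A linear function whose absolute value is the same number $c$ at all the points
$(1,q)$ equals $\pm cp$. Applying this to the $m$ pairs in turn, we get
$|\Sigma|=\prod|p_i|$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{sw}.}
We use the form $\w'$ and the function $r'$ from Lemma \ref{flip} of the
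Appendix. The segments $\ell_1,\ell_2$ lie in two planes $y=\mathrm{const}$, and we
may assume that their projections to the $(r,x)$-plane cross at the origin.

The surface $D\cap B$ is the product of $S^1$ with $m$ strands near $\ell_1$ and
$m$ strands near $\ell_2$. Move these strands inside the tubes, by an isotopy which
preserves $r$ and is fixed near $\d I$, so that near $r=0$ they become the
translates of $\ell_1$ and $\ell_2$ by $i\delta\,\d_x$, $i=1,\dots,m$. If $g$ and
$\delta$ are small, the strands stay $C^1$-close to the $\ell_a$. Let $\eta_i$ be the
segment in the line $r=0$, $x=i\delta$ which joins the two strands with number $i$.
These are our bridges. Each lies both in a level of $r$ and in a level of $r'$.

Reverse the orientations of $C_1$ and of its normal bundle. The zeros of $g$
remain positive. By Lemmas \ref{flip} and \ref{small} and the uniqueness of
tubular neighborhoods, an isotopy fixed on $B$ makes $D$ symplectic for $\w'$.
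Then the branched covering $\pi\colon Y\to Z$ carries the symplectic form
$$
\Omega=\pi^*\w'+\e\,d\bigl(\psi(|w|)\,|w|^2\alpha\bigr).
$$
Here $w$ is a normal coordinate along the ramification surface, $\alpha$ is an
angular form for the co-orientation determined by $\w'$, $\psi$ is a cut-off
function, and $\e>0$ is small. Indeed, in $\Omega^2$ the term of order $0$ in $\e$
is non-negative and vanishes only on the ramification surface, and there the
term of order $1$ is positive.

Over $B$ we take the added form to be pulled back from $I\times F$, so that
$\iota_{\d_\theta}\Omega=d(r'\circ\pi)$. The function $r'\circ\pi$ has no critical
points on $I\times F$, since the strands are transverse to the levels of $r'$. The
product of $S^1$ with any curve in one of its levels is Lagrangian. So the tori
$T_i=S^1\times v_i$, with corners rounded, are Lagrangian for $\Omega$. The
Lagrangian push-off $\lambda_i'$ of $v_i$ is given by a vector field transverse
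to the levels of $r'$.

On the other hand, regluing by $\tau_{v_i}^{\,j_i}$ is the surgery on $T_i$ which kills
$\mu_i\pm j_i\lambda_i$. Here $\lambda_i$ is the framing of $v_i$ by the surface $F$, and
is given by a vector field transverse to the levels of $r$.

Let $w_a$ be the direction vector of $\ell_a$ with $dr(w_a)>0$, and parametrize
$\eta_i$ by $c\in[0,1]$, starting near $\ell_1$. As $dr'(w_1)<0<dr'(w_2)$, the
framings $\lambda_i$ and $\lambda_i'$ are given by the lifts of the fields
$$
(1-c)w_1+cw_2\qquad\text{and}\qquad-(1-c)w_1+cw_2 .
$$
Both are tangent to the branch locus at the ends of $\eta_i$, and one of them makes
half a turn relative to the other. The circle $v_i$ consists of two lifts of
$\eta_i$, and the covering preserves orientation, so the two half-turns add up. Hence
$\lambda_i=\lambda_i'\pm\mu_i$.

The surgery thus kills $(1+\epsilon_ij_i)\mu_i\pm j_i\lambda_i'$, where the sign
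$\epsilon_i$ does not depend on the exponents. Finally, $Y$ has the Euler
characteristic and the signature of the algebraic surface of degree $4m$. So the
complement of the tori has $b_2^+\ge2\binom{4m-1}3+1-m>1$, and Lemma \ref{surgery}
applies. \qed

\section{The case of higher dimensions}\label{higher}

Let $Y\subset\Cp n$, $n\ge3$, be a connected symplectic hypersurface of degree
$d$. It is the zero set of a smooth section $f$ of $\mathcal O(d)$ with
$\{\nabla f\}>0$ along $Y$. We view $f$ as a continuous function on $\C^{n+1}$
satisfying $f(\lambda x)=\lambda^df(x)$. As $H_1(\Cp n\stmin Y)=\Z/d$ is generated
by a meridian, the manifold $M=\{f=1\}$ is the maximal abelian covering of
$\Cp n\stmin Y$. The deck transformations are multiplications by $d$-th roots of
unity.

By Lemma \ref{small}, applied to $\Cp n\subset\Cp{n+1}$, the connected hypersurface
$Y'=\{f(x)=w^d\}\subset\Cp{n+1}$ is isotopic to a symplectic one, of degree $d$. Put
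$M'=\{f(x)-w^d=1\}$. Let $A=\Z^d/\Z(1,\dots,1)$, with $\Z/d$ acting by cyclic
permutations. The following is a version of the join theorem \cite{O}.

\begin{lem}\label{join}
There is an equivariant isomorphism $H^{n+2}_c(M')\cong H^{n+1}_c(M)\otimes A$.
\end{lem}

\begin{proof}
The closed set $f^{-1}[1,\infty)\cong M\times[1,\infty)$ has zero cohomology with
compact supports. So its complement $U\subset\C^{n+1}$ has $H^i_c(U)=0$ for
$i\ne2n+2$. The part of $M'$ over $U$ consists of $d$ copies of $U$. The rest of
$M'$ is equivariantly homeomorphic to $M\times K$, where
$K=\{w:w^d\in[0,\infty)\}$ is a union of $d$ rays. Hence
$H^i_c(M')=H^i_c(M\times K)$ for $i\le2n$. It remains to note that $H^*_c(K)$ is the
module $A$, placed in degree $1$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Let $p$ be a prime which does not divide $d$. We have already constructed a symplectic
hypersurface $Y_3\subset\Cp3$ of degree $d$ with $\pi_1=\Z/p$. Iterating the passage
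from $Y$ to $Y'$, we get symplectic hypersurfaces $Y_n\subset\Cp n$ of degree $d$
and the coverings $M_n$ of their complements. By the transfer, the $p$-torsion of
$H^*_c(\Cp n\stmin Y_n)=H^*(\Cp n,Y_n)$ is the invariant part of the $p$-torsion of
$H^*_c(M_n)$.

The group $H^4(\Cp3,Y_3)$ contains $H^3(Y_3)=H_1(Y_3)=\Z/p$. So $H^4_c(M_3)$ has
non-zero invariant $p$-torsion. By Lemma \ref{join},
$$
H^{n+1}_c(M_n)=H^4_c(M_3)\otimes A^{\otimes(n-3)} .
$$
By Poincar\'e duality, the homology of $M_n$ has $p$-torsion. This homology is an
invariant of the homotopy type of $\Cp n\stmin Y_n$.

Over the algebraic closure of $\mathbb F_p$, the module $A$ is the sum of all
non-trivial characters of $\Z/d$. So $A^{\otimes(n-3)}\otimes\mathbb F_p$ has a
non-zero invariant vector unless $n=4$. For $n\ne4$ it follows that
$H^{n+1}(\Cp n,Y_n)$ has $p$-torsion. After localization at $p$, the restriction
$H^i(\Cp n)\to H^i(Y_n)$ is split injective for $i\le2n-2$, since $h^{n-1}[Y_n]=d$
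is invertible. Thus the localized group $H^{n+1}(\Cp n,Y_n)$ is a direct summand of the
localized $H^n(Y_n)$, and the latter has $p$-torsion too.

All these groups are finitely generated, so each has torsion at finitely many
primes. Letting $p$ run through a sufficiently sparse sequence of primes, we obtain
the required family. \qed

\section{Appendix: Symplectic curves on the Kummer quartic}

Let $J=\R^4/\Z^4=S^1\times T^3$, with coordinates $(\theta,r,x,y)$ and the form
$\w_0=2(d\theta\wedge dr+dx\wedge dy)$. Let $Z^\circ$ be the quotient by $\pm1$ of
the complement in $J$ of small round balls about the $16$ fixed points. We first
construct $C$ in $Z^\circ$, adapting Auroux's example \cite{Gi}, and then
embed $Z^\circ$ in a quartic.

\smallskip
\noindent{\bf Proof of Proposition \ref{quartic}.}
Consider the following integer covectors $\alpha_a$ and vectors $w_a$ in the
$(r,x,y)$-space:
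$$
\begin{array}{l|l|l}
 &\alpha_1,\dots,\alpha_k& w_1,\dots,w_k\\ \hline
k=2&(1,1,0),\ (e-1,-1,0)&(1,e-1,0),\ (e-1)(1,-1,0)\\[2pt]
k=3&(1,1,0),\ (1,0,1),&(1,e-1,-1),\ (1,-1,e-1),\\
 &(e-2,-1,-1)&(e-2)(1,-1,-1)
\end{array}
$$
They satisfy
$$
\textstyle\sum\alpha_a=e\,dr,\qquad\sum w_a=e\,\d_r,\qquad
\alpha_a(w_b)=0\ \text{ for }a\ne b,
$$
and the numbers $\alpha_a(w_a)$, $\alpha_a(\d_r)$ and $dr(w_a)$ are positive.

Let $T_a\subset J$ be the product of $S^1$ with a union of parallel closed lines
in $T^3$ of total class $w_a$. Let $T_a'$ be the product of a point of $S^1$ with
a $2$-torus parallel to $\ker\alpha_a$. All these tori are symplectic. Take them
in generic position, and let $K_a$ be the union of $T_a$, $T_a'$ and their images
under $-1$. Then the $K_a$ miss the fixed points. They are pairwise disjoint:
generic lines in $T^3$ do not meet, the tori $\pm T'_a$ lie at different values of
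$\theta$, and $w_b$ is parallel to $\ker\alpha_a$ for $a\ne b$. Each $K_a$ is
connected, and has only positive transverse double points, since
$\alpha_a(w_a)>0$. Smoothing the double points of $K_a/{\pm1}$ symplectically, we
get disjoint connected symplectic surfaces $C_a\subset Z^\circ$.

Let $E$ and $E'$ be the $(\theta,r)$-torus and the $(x,y)$-torus. The preimage
of $C$ in $J$ has class $2e([E]+[E'])$, which is dual to $e[\w_0]$.

To get a box, start with a position in which one line of each direction $w_a$
passes through a generic point of $T^3$, everything else being generic. Then
shift these lines slightly. The product of $S^1$ with a small cylinder around this
point is disjoint from its image under $-1$, and projects to a box $B$ for $C$. It
cuts one of the tori forming $C_a$ along a non-separating circle, so
$C_a\stmin B$ is connected. For $k=2$ we place the origin of $r$ in $B$ at the level
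where the projections of $\ell_1$ and $\ell_2$ along $\d_y$ cross.

We recall some classical facts \cite{BL}. A point of the Siegel upper half-space
makes $(J,\w_0/2)$ a principally polarized abelian surface. The theta functions of
second order define an even holomorphic map $\kappa\colon J\to\Cp3$ with
$\kappa^*h=[\w_0]$. For a generic point, $\kappa$ identifies $J/{\pm1}$ with a
quartic having $16$ nodes. For the product $E\times E'$, it maps $J$ onto a
non-singular quadric, and the preimage of a generic line of either ruling is a pair of
opposite translates of $E$ or of $E'$.

Suppose that $e>4$. For the product structure, $e-4$ generic pairs of each of
these two kinds form the preimage of a surface of degree $e-4$. This curve misses
the box and the fixed points. It meets the preimage of $C$ transversally and
positively, because $dr(w_a)>0$ and $\alpha_a(\d_r)>0$. The same holds for a nearby
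non-singular curve $\kappa^{-1}(S)$. Now consider all pairs, consisting of a point
of the Siegel space and a surface $S$ of degree $e-4$, for which $\kappa^{-1}(S)$
is a non-singular curve missing the fixed points. They form the complement of a
proper analytic subset, hence a connected set. So our curve is isotopic, through
invariant symplectic surfaces missing the fixed points, to a curve
$\kappa^{-1}(S)$ for which the complex structure and $S$ are generic.

Any isotopy of symplectic submanifolds is induced by a Hamiltonian flow supported
near them: take the Hamiltonian to vanish on the submanifold and to have the
required normal derivative. This can be done equivariantly. Moving $Z^\circ$, $C$
and $B$ by such a flow, we may assume that the complex structure and $S$ are generic.
For $e=4$ we simply choose a generic complex structure.

Next we pass from $\w_0$ to $\w_1=\kappa^*\w$, which is K\"ahler away from the fixed
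points. Near a fixed point, $\w_0=i\d\bar\d|z|^2$ and $\w_1=i\d\bar\d\phi$ with
$\phi=O(|z|^4)$, since $\kappa$ is even. In a very small ball replace $|z|^2$ by a
regularized maximum of $|z|^2$ and $\phi+\delta$, with $\delta>0$ small. We get an
invariant form $\w_0'$ which equals $\w_0$ outside these balls, equals $\w_1$ near
the fixed points, and is K\"ahler away from them. The form $\w_1-\w_0'$ has an
invariant primitive vanishing near the fixed points. Moser's argument for the
segment between the two forms now embeds $Z^\circ$ symplectically in the smooth part of
the nodal quartic. The curve $\kappa^{-1}(S)$ is symplectic for all forms of the
segment. So, after one more Hamiltonian isotopy, it is mapped onto the
section of the quartic by $S$.

Finally, symplectic parallel transport in a generic pencil embeds $Z^\circ$ in a
nearby non-singular quartic $Z$. The conditions on $H=S\cap Z$ are open, so they
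persist. The rest of $Z$ consists of $16$ Milnor fibers of nodes, that is, disc
bundles over $S^2$ of Euler number $-2$. Hence $H_2(Z;\Q)$ is spanned by
$H_2(Z^\circ;\Q)$ and the $16$ vanishing spheres. The class dual to $C$ and the class
$eh$ both vanish on the spheres. They agree on $H_2(Z^\circ;\Q)$, as their pull-backs
to the double covering agree. Since $H^2(Z)$ has no torsion, $C$ is dual to $eh$. \qed

\begin{lem}\label{flip}
For $k=2$ there is a symplectic form $\w'$ on $Z$, defining the same orientation,
such that $(-C_1)\cup C_2$ is isotopic to an $\w'$-symplectic surface by an isotopy
fixed on $B$. On $B$ the form $\w'$ has constant coefficients, and
$\iota_{\d_\theta}\w'=dr'$, where $r'$ is a linear function of $r$ and $x$ with
$dr'(w_1)<0<dr'(w_2)$.
\end{lem}

\begin{proof}
Put $A_a=\frac2e\bigl(d\theta\wedge\alpha_a+\iota_{w_a}(dr\wedge dx\wedge dy)\bigr)$.
Then $\w_0=A_1+A_2$ and $A_1\wedge A_2=0$, and $A_b$ vanishes on the tori of $K_a$ for
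$a\ne b$. The form $\w'=A_2-A_1$ therefore has the same square as $\w_0$. It
equals $-\w_0$ on the tori of $K_1$ and $\w_0$ on those of $K_2$. Reversing both
branches of a double point does not change the isotopy class of its smoothing,
which gives the claim about $C$. Also $dr'=\frac2e(\alpha_2-\alpha_1)$, which has
the stated properties.

It remains to extend $\w'$ from $Z^\circ$ to $Z$. Choose a linear complex
structure compatible with $\w'$, and resolve the $16$ singular points of $J/{\pm1}$
symplectically, changing the form only outside $Z^\circ$. This again fills the
boundary components of $Z^\circ$ with disc bundles of Euler number $-2$. Every
orientation preserving diffeomorphism of $\Rp3$ is isotopic to the identity
\cite{B}. So the resulting manifold is diffeomorphic to $Z$ relative to $Z^\circ$.
\end{proof}

\end{document}
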